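\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\cris}{{\operatorname{cris}}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Isogeny classes of principally polarized abelian varieties with prescribed reduction at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the determinant characters of isotropic subgroups of abelian varieties.
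With them we extend the uniform bounds of Mazur and Kenku for isogenies of elliptic curves to principally polarized abelian varieties of any dimension, under a condition on the reduction at a single prime $q$.
The bounds depend only on the dimension, on the degree of the ground field, and on $q$.
\end{abstract}

\section{Introduction}

In 1978 Mazur \cite{Mazur} determined the prime degrees of isogenies between elliptic curves over $\Q$.
Kenku \cite{Kenku} completed the list of cyclic isogenies, and deduced that an isogeny class over $\Q$ has at most eight members.
Mazur's analysis of the character on the kernel of an isogeny was carried over to number fields by Momose \cite{Momose}, and to determinants of subquotients of $A[\ell]$, for an abelian variety $A$, by Larson--Vaintrob \cite{LV}.
Banwait--Derickx \cite{BD} obtained bounds depending only on the degree of the field for several classes of isogenies of elliptic curves.

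In higher dimension, Faltings \cite{Faltings} proved in 1983 that every isogeny class over a number field $K$ is finite.
Its size is expected to be bounded in terms of the dimension and $[K:\Q]$; for example, this would follow from Coleman's conjecture on endomorphism rings \cite{Remond}.
However, the isogeny estimates of Masser--W\"ustholz \cite{MW} involve the height of $A$.
Raynaud \cite{RaynaudH} bounded the variation of the height in an isogeny class, which does not give a uniform bound for the number of its members.
For a given principally polarized surface over $\Q$ with no extra endomorphisms, van Bommel--Chidambaram--Costa--Kieffer \cite{BCCK} compute the principally polarized members of its class, using tests of Dieulefait \cite{Dieulefait} on Frobenius polynomials.

Recently Konstantinou \cite[Theorem 9.4]{Konstantinou} bounded the isogeny class of $A$ in terms of the dimension alone, provided that a decomposition group at a place not dividing $\ell$ acts absolutely irreducibly on $V_\ell A$.
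At such a place $A$ cannot be semistable.
Turcas \cite{Turcas} deduced uniform bounds for elliptic curves from the Bombieri--Lang conjecture.
He reports that a proof of Vojta's conjecture has been announced by Alp\"oge, with the proofs omitted.
We use no such conjecture.

In this paper we obtain uniform bounds from one place of good, or potentially good, reduction.
Let $A$ be a principally polarized abelian variety of dimension $g$ over $K$, and let $I(A/K)$ be the set of $K$-isomorphism classes of principally polarized abelian varieties which are isogenous to $A$ over $K$.
The isogenies need not respect the polarizations.
At a place $v$ of potentially good reduction, the eigenvalues of Frobenius form $g$ pairs $\{\alpha_i, \overline{\alpha}_i\}$.
By a \emph{transversal product} at $v$ we mean a nonempty product which takes at most one factor from each pair.

\begin{theorem}[Corollary \ref{degree}] \label{intro:degree}
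For positive integers $g, d$ and a prime $q$, there exists a constant $C(g,d,q)$ with the following property.
Let $[K:\Q] \le d$, and let $A/K$ be principally polarized of dimension $g$.
Assume that a place $v$ above $q$ satisfies the following two conditions:
\begin{enumerate}
\item The variety $A$ has potentially good reduction at $v$.
\item No positive power of a transversal product at $v$ lies in the group generated by $q$ and the Weil numbers of $A$ at the other places above $q$.
\end{enumerate}
Then $\# I(A/K) \le C(g,d,q)$, and $A$ is connected to each member of $I(A/K)$ by a $K$-isogeny of degree at most $C(g,d,q)$.
\end{theorem}

Nothing is assumed about the height of $A$ or about its reduction away from $q$.
If $v$ is the only place above $q$, then the second condition holds whenever $q, \alpha_1, \dots, \alpha_g$ are multiplicatively independent.
For surfaces the result takes a simple form.

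\begin{theorem}[Corollary \ref{surfaces}] \label{intro:surfaces}
Let $A/\Q$ be a principally polarized abelian surface with good reduction at $q$, and assume that the reduction is geometrically simple.
Then $\# I(A/\Q) \le C(2,1,q)$.
In particular, at most $C(2,1,q)$ curves of genus two over $\Q$ have the same $L$-function as $A$.
\end{theorem}

Over a fixed field the other places above $q$ can be ignored.

\begin{theorem}[Corollary \ref{fixed}] \label{intro:fixed}
Let $v$ be a finite place of a number field $K$, and let $A/K$ be principally polarized of dimension $g$, with potentially good reduction at $v$.
Assume that no positive power of a transversal product at $v$ lies in the Galois closure of $K/\Q$.
Then the conclusions of Theorem \ref{intro:degree} hold with a constant depending only on $g$, $K$, and $v$.
\end{theorem}

These theorems do not settle the uniformity problem in general.
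They need the hypothesis at $v$, and they count only the principally polarized members of the class.
Moreover our bound for the primes dividing the degrees is effective, but our bound for their exponents is not.

The use of determinant characters, class field theory, and Weil numbers is due to \cite{Serre,Mazur,Faltings,RaynaudH,Momose,LV}.
As in \cite{Faltings,BD}, we eliminate the dependence on the field by evaluating the character at a rational prime.
This method cannot exclude all Galois stable subspaces of $A[\ell]$, because a symplectic subspace always has a power of the cyclotomic character as its determinant.
It does exclude the isotropic ones, as in the tests of \cite{Dieulefait,BCCK} for surfaces.
We show that this suffices to control $I(A/K)$, also when $A$ has extra endomorphisms.
Powers of small primes, including $q$, are treated by taking limits of abelian varieties over local fields.

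In Section \ref{section:admissible} we define a condition which contains the hypotheses of the three theorems.
In Section \ref{section:isotropic} we reduce the theorems to a statement on isotropic submodules of Tate modules.
In Section \ref{section:local} we compute the determinant characters over local fields.
In Section \ref{section:global} we combine these computations by the reciprocity law, deduce the theorems, and give examples.

\textit{Notation.}
Number fields are subfields of $\Qbar \subseteq \C$, and for each prime $\ell$ we fix an embedding $\Qbar \to \Qbar_\ell$.
The absolute Galois group of a field $k$ is $G_k$, and $\chi$ is the $\ell$-adic cyclotomic character or its reduction.
For a principally polarized abelian variety, $\langle \ , \ \rangle$ denotes the Weil pairing on $T_\ell A$, with values in $\Z_\ell$ after a choice of generator of $\Z_\ell(1)$.
We put $V_\ell A = T_\ell A \otimes \Q$ and $\hat{T} A = \prod_\ell T_\ell A$.
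For a local field $L$ we regard a character of $G_L$ as a character of $L^*$, with uniformizers corresponding to arithmetic Frobenius elements.
Thus, if $L$ is finite over $\Q_\ell$, then
\begin{equation} \label{cyclotomic}
\chi(x) = \ell^{\ord_\ell N_{L/\Q_\ell}(x)} N_{L/\Q_\ell}(x)^{-1}.
\end{equation}
Finally we put $N = \# \GL_{2g}(\Z/12)$.

\section{Definition of admissible places} \label{section:admissible}

Let $L$ be a finite extension of $\Q_p$ with residue field $\F_Q$.
Let $A/L$ be a principally polarized abelian variety of dimension $g$ all of whose $12$-torsion points are rational.
We recall the following facts from \cite[Expos\'e IX]{SGA7} and \cite[Chapters II and III]{FaltingsChai}.

The variety $A$ is semistable.
Its Raynaud extension is an extension of a principally polarized abelian scheme $B/O_L$ by a torus, of rank $t$ say.
We call $B$ the abelian part of $A$.
For every prime $\ell$, including $p$, the module $T_\ell A$ has a $G_L$-stable filtration with graded pieces
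\begin{equation} \label{filtration}
\Z_\ell(1)^t, \qquad T_\ell B, \qquad \Z_\ell^t.
\end{equation}
(The torus is split, because an integral matrix of finite order which is trivial modulo $12$ is trivial.)
In particular the points of $B[12]$ are rational.
If $\ell \ne p$, then every inertia element $\sigma$ satisfies $(\sigma - 1)^2 = 0$ on $T_\ell A$.
The variety $A$ has good reduction if and only if $t = 0$.

The \emph{Weil numbers} of $A/L$ are the roots of the characteristic polynomial of Frobenius of the special fiber of $B$.
They are algebraic integers with all conjugates of absolute value $\sqrt{Q}$.
If $t = 0$, we list them as $\alpha_1, \overline{\alpha}_1, \dots, \alpha_g, \overline{\alpha}_g$, where $\alpha_i \overline{\alpha}_i = Q$.
A \emph{transversal product} is a number $\prod_{i \in J} \beta_i$, where $\varnothing \ne J \subseteq \{1, \dots, g\}$ and $\beta_i \in \{ \alpha_i, \overline{\alpha}_i \}$.

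Now let $A$ be principally polarized over a number field $K$.
For a finite place $w$ we put $L_w = K_w(A[12])$, whose degree over $K_w$ divides $N$.
The Weil numbers and the transversal products at $w$ are those of $A/L_w$.

\begin{definition} \label{def:admissible}
Let $\pi$ be a nonzero integer of $K$ and $v$ a place dividing $\pi$.
Let $R \subseteq \Qbar^*$ be the group generated by the conjugates of $\pi$ over $\Q$, the rational primes dividing $N_{K/\Q}(\pi)$, and the Weil numbers of $A$ at the places $w \ne v$ dividing $\pi$.
We say that $v$ is \emph{$\pi$-admissible} for $A$ if the following hold:
\begin{enumerate}
\item The variety $A$ has potentially good reduction at $v$.
\item For every transversal product $\gamma$ at $v$ and every $n \ge 1$, we have $\gamma^n \notin R$.
\end{enumerate}
We denote by $\mathcal{A}(g,d,\pi)$ the set of triples $(K, A, v)$ such that $\pi \in K$, $[K:\Q] \le d$, $A/K$ is principally polarized of dimension $g$, and $v$ is $\pi$-admissible for $A$.
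\end{definition}

Enlarging $L_w$ replaces the Weil numbers by their powers.
Hence admissibility is invariant under $K$-isogenies.
For the same reason, at a place of good reduction we may test it with the eigenvalues over the residue field of $K_w$.

\begin{lemma} \label{distinct}
Let $(K,A,v) \in \mathcal{A}(g,d,\pi)$.
Then the $2g$ Weil numbers at $v$ are distinct.
The algebra $\End^0_K A$ is commutative, and its isomorphism class lies in a finite set depending only on $g$, $d$, and $\pi$.
\end{lemma}

\begin{proof}
The cardinality $Q$ of the residue field of $L_v$ lies in $R$.
If $\alpha_i = \overline{\alpha}_i$, then $\alpha_i^2 = Q$.
If $\alpha_i$ equals $\alpha_j$ or $\overline{\alpha}_j$ for some $j \ne i$, then $Q$ is itself a transversal product.
Both are excluded, so the Frobenius polynomial $P$ has no multiple root.
The centralizer of Frobenius in the endomorphisms of a rational Tate module then has dimension $2g$.
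Hence the endomorphism algebra of the special fiber is $\Q[X]/P$, and $\End^0_K A$ embeds in it.
Since $Q$ is bounded, there are finitely many possible $P$, and each of the \'etale algebras $\Q[X]/P$ has finitely many subalgebras.
\end{proof}

\section{Isotropic submodules and isogeny classes} \label{section:isotropic}

In this section all abelian varieties are principally polarized of dimension $g$ over a number field $K$, and $M$ is a positive integer.

\begin{definition} \label{def:anisotropic}
We call a $\Z_\ell$-submodule $U \subseteq T_\ell A$ \emph{primitive} if $U \not\subseteq \ell T_\ell A$.
We say that $A$ is \emph{$M$-anisotropic} if, for every prime $\ell$, every primitive $G_K$-stable $U \subseteq T_\ell A$ satisfies
\begin{equation*}
\langle U, U \rangle \subseteq \ell^n \Z_\ell \ \Longrightarrow \ n \le \ord_\ell M.
\end{equation*}
\end{definition}

Assume that $\End^0_K A$ is commutative, and let $F$ be the subalgebra fixed by the Rosati involution.
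It is a product of totally real fields, of dimension at most $g$ over $\Q$.
By commutativity it does not depend on the polarization.
Let $O_F$ be its maximal order and $\Delta$ its discriminant.
First we bound the conductor of $F \cap \End_K A$.

\begin{lemma} \label{conductor}
If $A$ is $M$-anisotropic, then $M^{4g} O_F \subseteq \End_K A$.
\end{lemma}

\begin{proof}
Fix $\ell$, and put $T = T_\ell A$ and $\delta = \ord_\ell M$.
For $y \in O_F$, let $n \ge 0$ be minimal such that $\ell^n y T \subseteq T$.
It suffices to show that $n \le 4g\delta$.
Suppose $n > 0$ and put $x = \ell^n y$.
Since $x$ is not nilpotent, for each $k \ge 1$ there is a largest integer $c_k$ with $x^k T \subseteq \ell^{c_k} T$.
The sequence $c_k$ is nondecreasing, and $c_1 = 0$.
The characteristic polynomial of $y$ is integral, so the Cayley--Hamilton theorem gives $c_{2g} \ge n$.

The module $U = \ell^{-c_k} x^k T$ is primitive and $G_K$-stable.
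Since $\langle x^k a, x^k b \rangle = \langle x^{2k} a, b \rangle$, we have $\langle U, U \rangle \subseteq \ell^{c_{2k} - 2c_k} \Z_\ell$.
Hence $c_{2k} \le 2 c_k + \delta$, and by induction $c_{2^s} \le (2^s - 1)\delta$.
Choosing $s$ with $2g \le 2^s < 4g$, we obtain $n \le c_{2^s} \le 4g\delta$.
\end{proof}

\begin{proposition} \label{isogeny}
Let $A$ and $A'$ be $K$-isogenous and $M$-anisotropic, and assume that $\End^0_K A$ is commutative.
Then there exists a $K$-isogeny $A \to A'$ whose degree is bounded in terms of $g$, $M$, and $F$.
\end{proposition}

\begin{proof}
By means of a quasi-isogeny we regard $\hat{T} A'$ as a lattice in $\hat{T} A \otimes \Q$.
The Weil pairing of $A'$ is then $\langle \beta x, y \rangle$ for some $\beta \in F^*$.
Put
\begin{equation*}
c = M^{4g}, \qquad \Lambda = O_F \hat{T} A, \qquad \Lambda' = O_F \hat{T} A'.
\end{equation*}
By Lemma \ref{conductor} we have $c\Lambda \subseteq \hat{T} A \subseteq \Lambda$ and $c\Lambda' \subseteq \hat{T} A' \subseteq \Lambda'$.
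Let $\mathfrak{a}$ be the largest fractional ideal of $F$ such that $\Lambda'' := \mathfrak{a}\Lambda'$ is contained in $\Lambda$.
Multiplying the quasi-isogeny by an element of $F^*$, we may assume that $\mathfrak{a}$ lies in a fixed set of representatives of the ideal classes.

Write $X^\vee$ for the dual of a lattice $X$ with respect to $\langle \ , \ \rangle$.
We have $(\hat{T} A)^\vee = \hat{T} A$ and $(\hat{T} A')^\vee = \beta \hat{T} A'$.
Hence, with $\mathfrak{b} = \beta^{-1} \mathfrak{a}^2$,
\begin{equation} \label{duals}
c^2 \Lambda \subseteq \Lambda^\vee, \qquad
c^2 \mathfrak{b}^{-1} \Lambda'' \subseteq (\Lambda'')^\vee \subseteq \mathfrak{b}^{-1} \Lambda''.
\end{equation}
Since $\Lambda^\vee \subseteq (\Lambda'')^\vee$, it follows that $c^2 \mathfrak{b} \Lambda \subseteq \Lambda''$.

Next we bound $\mathfrak{b}$.
Let $\mathfrak{l}$ be a maximal ideal of $O_F$ above $\ell$, with ramification index $e$, and suppose that $\ord_\mathfrak{l} \mathfrak{b} \ge en$.
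The $\mathfrak{l}$-component $U = c\Lambda''_\mathfrak{l}$ is a $G_K$-stable submodule of $T_\ell A$, and $\langle U, U \rangle \subseteq \ell^n \Z_\ell$ by \eqref{duals}.
By the maximality of $\mathfrak{a}$ we have $\Lambda''_\mathfrak{l} \not\subseteq \ell \Lambda$.
Thus $\ell^{-k} U$ is a primitive submodule of $T_\ell A$ for some $0 \le k \le \ord_\ell c$.
It follows that $n - 2k \le \ord_\ell M$, and so $n \le \ord_\ell (Mc^2)$.
Therefore
\begin{equation*}
\ord_\mathfrak{l} \mathfrak{b} \le e \ord_\ell(Mc^2) + e - 1 \le \ord_\mathfrak{l}(Mc^2\Delta).
\end{equation*}
Consequently $Mc^4 \Delta \Lambda \subseteq \mathfrak{a}\Lambda' \subseteq \Lambda$.
Hence there is an integer $m \ge 1$, depending only on $g$, $M$, and $F$, such that $m \hat{T} A \subseteq \hat{T} A' \subseteq m^{-1} \hat{T} A$.
Then $m$ times the quasi-isogeny is an isogeny of degree at most $m^{4g}$.
\end{proof}

\begin{lemma} \label{counting}
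Assume that $\End^0_K A$ is commutative, and that every member of $I(A/K)$ receives a $K$-isogeny of degree at most $D$ from $A$.
Then $\# I(A/K)$ is bounded in terms of $g$ and $D$.
\end{lemma}

\begin{proof}
The underlying varieties are quotients of $A$ by subgroups of $A[D!]$, so their number is bounded.
Let $(A', \lambda')$ be a member.
Every principal polarization of $A'$ over $K$ is $\lambda' \circ u$ for a unit $u$ of the order $F \cap \End_K A'$.
For another such unit $\varepsilon$, the pullback of $\lambda' \circ u$ by $\varepsilon$ is $\lambda' \circ u\varepsilon^2$.
By Dirichlet's theorem the unit group is generated by at most $g$ elements.
Thus $A'$ has at most $2^g$ principal polarizations up to isomorphism.
\end{proof}

\section{Characters of isotropic subgroups over local fields} \label{section:local}

In this section $L$ is a finite extension of $\Q_p$, with ramification index $e$ and residue field $\F_Q$.
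All abelian varieties over $L$ are principally polarized of dimension $g$, with rational $12$-torsion.
For a $G_L$-stable free $\Z/\ell^j$-submodule $W \ne 0$ of $A[\ell^j]$, let $\psi_W \colon G_L \to (\Z/\ell^j)^*$ be the determinant of the action on $W$.
We consider the following condition:
\begin{itemize}
\item[$(*)$] The variety $A$ has good reduction, its $2g$ Weil numbers are distinct, and $W$ is isotropic.
\end{itemize}

First we treat the case $\ell \ne p$.

\begin{lemma} \label{unramified}
If $\ell \ne p$, then $\psi_W$ is unramified modulo $\ell^{\lceil j/2 \rceil}$.
\end{lemma}

\begin{proof}
For an inertia element $\sigma$, lift the matrix of $\sigma - 1$ on $W$ to a matrix $X$ over $\Z_\ell$.
Since $X^2 \equiv 0 \bmod \ell^j$, the eigenvalues of $X$ have valuation at least $j/2$.
Hence so does $\det(1 + X) - 1$.
\end{proof}

\begin{lemma} \label{frobenius}
Assume that $\ell \ne p$ and $j = 1$.
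Then the value of $\psi_W$ at Frobenius is the reduction of a product of at most $2g$ factors, each of which is $Q$ or a Weil number of $A$.
If $(*)$ holds and $\ell$ does not divide the discriminant of the Frobenius polynomial, then this value is the reduction of a transversal product.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{filtration}.
In the second case, Frobenius has distinct eigenvalues on $A[\ell] \otimes \overline{\F}_\ell$, so $W \otimes \overline{\F}_\ell$ is a sum of eigenlines.
Frobenius multiplies the pairing by $Q$.
Hence the line belonging to $\alpha_i$ is orthogonal to all eigenlines except the one belonging to $\overline{\alpha}_i$, and by nondegeneracy it pairs nontrivially with that one.
Thus an isotropic subspace contains at most one of these two lines.
\end{proof}

Next we treat the case $\ell = p$.

\begin{lemma} \label{tame}
Assume that $\ell = p \ge 5$ and $j = 1$.
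Then there exists an integer $0 \le b \le 2ge$ such that $\psi_W^e = \chi^b$ on the inertia group.
\end{lemma}

\begin{proof}
By \eqref{filtration}, every simple subquotient of $W$ under inertia comes from a finite flat group scheme over the strict henselization of $O_L$.
By \cite[Corollaire 3.4.4]{Raynaud}, inertia acts on such a subquotient, of dimension $s$ say, through a product of the $s$ fundamental characters of level $s$, with exponents between $0$ and $e$.
Its determinant is therefore $\theta^{b'}$ with $0 \le b' \le se$, where $\theta$ is the fundamental character of level one.
Since $\theta^e = \chi$ by \cite[Proposition 8]{Serre}, the lemma follows.
\end{proof}

For a fixed $\ell$ and growing $j$ we pass to a limit.
When we take a subsequence of a sequence $W_j \subseteq A_j[\ell^j] = T_\ell A_j / \ell^j$, we renumber it and reduce its $j$-th term modulo $\ell^j$.

\begin{proposition} \label{limit}
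Let $\ell$ be any prime.
For $j \ge 1$, let $A_j/L$ and $W_j \subseteq A_j[\ell^j]$ be as above.
After passing to a subsequence, the $A_j$ have the same Weil numbers, and the $\psi_{W_j}$ are the reductions of one character $\psi \colon G_L \to \Z_\ell^*$.
Moreover there exist an integer $a$ and a product $\gamma$ of these Weil numbers, possibly empty, such that for $x \in L^*$ we have the following:
\begin{enumerate}
\item If $\ell \ne p$, then $\psi(x) = (Q^a \gamma)^{\ord_L x}$.
\item If $\ell = p$, then $\psi(x) = \chi(x)^b (Q^a \gamma)^{\ord_L x}$ for an integer $b$ independent of $x$.
\end{enumerate}
If every $(A_j, W_j)$ satisfies $(*)$, then we can take $\gamma$ to be a transversal product.
\end{proposition}

\begin{proof}
We may assume that the toric rank of $A_j$ and the rank of $W_j$ are constant.
Choose $m \in \{3, 4\}$ prime to $p$.
The abelian parts $B_j$, with level-$m$ structures, are $O_L$-points of a fine moduli scheme of finite type.
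The set of such points is compact.
Thus we may assume that they converge to a principally polarized abelian scheme $B$, and that all of them have the same special fiber as $B$.

For each $k$, the isomorphisms between the universal $\ell^k$-torsion and $B[\ell^k]$ which respect the pairings form a finite \'etale scheme over the generic fiber of the moduli scheme.
It has an $L$-point above $B$, and hence above all nearby $L$-points, by the implicit function theorem.
Therefore $B_j[\ell^k] \simeq B[\ell^k]$, as $G_L$-modules with pairings, for large $j$.

The group $G_L$ has finitely many open subgroups of each index.
Hence for each $k$ the $G_L$-modules $T_\ell A_j/\ell^k$ with $j \ge k$, equipped with the pairing, the filtration \eqref{filtration}, and the image of $W_j$, fall into finitely many isomorphism classes.
By a diagonal argument we may assume that the class is constant for $j \ge k$.
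Taking the projective limit, we obtain a filtered symplectic $G_L$-module $T$ with a stable direct summand $W$.
The character $\psi = \det W$ reduces to every $\psi_{W_j}$.

The middle graded piece of $T$ is isomorphic to $T_\ell B$ modulo every $\ell^k$, and so, by compactness, it is isomorphic to $T_\ell B$.
Intersecting $W \otimes \Q$ with the filtration, we find that $\psi$ is a power of $\chi$ times $\det U$, for a subrepresentation $U \subseteq V_\ell B$.
If $(*)$ holds, then $T \simeq T_\ell B$ with the pairings, and $U = W \otimes \Q$ is nonzero and isotropic.

If $\ell \ne p$, then $\chi$ and $U$ are unramified.
The first formula follows, with $\gamma$ the product of the eigenvalues of Frobenius on $U$.

If $\ell = p$, then $V_p B$ and $U$ are crystalline.
Write $Q = p^f$.
By the crystalline comparison theorem and \cite{KM}, the eigenvalues of $\varphi^{-f}$ on $D_\cris(V_p B)$ are the Weil numbers.
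Let $\gamma$ be the determinant of $\varphi^{-f}$ on the subspace $D_\cris(U)$.
The character $\det U$ is crystalline with values in $\Z_p^*$, so it equals $\chi^{b'} \eta$ with $b' \in \Z$ and $\eta$ unramified (see \cite{Fontaine} for these facts on crystalline representations).
On $D_\cris(\chi^{b'} \eta)$ the operator $\varphi^{-f}$ is $Q^{b'}$ times the value of $\eta$ at Frobenius.
This value is therefore $Q^{-b'} \gamma$, and the second formula follows.

Finally suppose that $(*)$ holds.
Then $U$ (respectively $D_\cris(U)$) is isotropic for a perfect pairing.
Frobenius (respectively $\varphi^{-f}$) multiplies this pairing by $Q$ and has distinct eigenvalues.
As in Lemma \ref{frobenius}, the product $\gamma$ is transversal.
\end{proof}

\section{Characters of isotropic subgroups over global fields} \label{section:global}

Fix $g$, $d$, and $\pi$.
Let $(K,A,v) \in \mathcal{A}(g,d,\pi)$, and let $\psi$ be a homomorphism from $G_K$ to a finite abelian group.
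For a finite place $w$, write $\psi_w$ for its restriction to $G_{L_w}$.
Restriction of characters corresponds to the norm, and $N_{L_w/K_w}(\pi) = \pi^{[L_w:K_w]}$.
Hence the reciprocity law for $\pi^N$ reads
\begin{equation} \label{reciprocity}
\prod_{w \nmid \infty} \psi_w(\pi)^{N/[L_w:K_w]} = 1.
\end{equation}
The infinite places do not contribute, because $N$ is even.
Note that no class number or unit of $K$ enters this formula.

\begin{proposition} \label{large}
There exists an effective constant $\ell_0(g,d,\pi)$ such that, for every $(K,A,v) \in \mathcal{A}(g,d,\pi)$ and every prime $\ell > \ell_0$, the module $A[\ell]$ has no nonzero $G_K$-stable isotropic subspace.
\end{proposition}

\begin{proof}
In this proof ``bounded'' means effectively bounded in terms of $g$, $d$, and $\pi$.
The residue fields of $L_w$ for $w \mid \pi$ are bounded, so the Weil numbers at these places lie in a fixed finite set.
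By Lemma \ref{distinct}, we may assume that $\ell$ divides neither $6 N_{K/\Q}(\pi)$ nor the discriminant of the Frobenius polynomial at $v$.

Let $\psi$ be the determinant of a nonzero stable isotropic subspace.
We raise \eqref{reciprocity} to the power $(dN)!$, which is divisible by the absolute ramification index of every $L_w$.
Its factors are then as follows.
\begin{enumerate}
\item If $w \nmid \ell\pi$, then the factor is $1$ by Lemma \ref{unramified}.
\item If $w \mid \ell$, then by Lemma \ref{tame} and \eqref{cyclotomic} it is the reduction of the inverse of a product of a bounded number of conjugates of $\pi$.
\item If $w \mid \pi$ and $w \ne v$, then by Lemma \ref{frobenius} it is the reduction of a product of a bounded number of the generators of $R$ listed in Definition \ref{def:admissible}.
\item If $w = v$, then by the same lemma it is the reduction of $\gamma^n$, where $\gamma$ is a transversal product and $n \ge 1$ is bounded.
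\end{enumerate}
Thus a prime above $\ell$ divides an algebraic integer $\gamma^n \rho_1 - \rho_2$, where $\rho_1$ and $\rho_2$ are products of a bounded number of generators of $R$.
This integer lies in an effectively determined finite set, and it is nonzero since $v$ is admissible.
Hence $\ell$ is bounded.
\end{proof}

\begin{proposition} \label{small}
For every prime $\ell$ there exists an integer $\delta_\ell = \delta_\ell(g,d,\pi) \ge 0$ with the following property.
If $(K,A,v) \in \mathcal{A}(g,d,\pi)$, and if a primitive $G_K$-stable $U \subseteq T_\ell A$ satisfies $\langle U, U \rangle \subseteq \ell^n \Z_\ell$, then $n \le \delta_\ell$.
\end{proposition}

\begin{proof}
Suppose the contrary.
Then for every $j$ there exist $(K_j, A_j, v_j) \in \mathcal{A}(g,d,\pi)$ and a primitive stable $U_j \subseteq T_\ell A_j$ with $\langle U_j, U_j \rangle \subseteq \ell^j \Z_\ell$.

First we construct free isotropic subgroups.
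By choosing symplectic bases, we identify every $T_\ell A_j$ with $T = \Z_\ell^{2g}$.
Each $T/\ell^k$ has finitely many submodules.
Hence, after passing to a subsequence, there is a submodule $U \subseteq T$ such that $U_j + \ell^j T = U + \ell^j T$ for all $j$.
It is nonzero and isotropic, and so is the direct summand $W = T \cap \Q_\ell U$.
Choose $c \ge 0$ with $\ell^c W \subseteq U$.
For $\sigma \in G_{K_j}$ and $j > c$ we have $\ell^c \sigma W \subseteq W + \ell^j T$.
Since $T/W$ is torsion free, this gives $\sigma W \subseteq W + \ell^{j-c} T$.
After renumbering, we therefore have nonzero free isotropic $G_{K_j}$-stable submodules $W_j \subseteq A_j[\ell^j]$.
Let $\psi_j$ be their determinants.

Next we make the local data constant.
The number of places of $K_j$ dividing $\ell\pi$ is bounded, and each $\Q_p$ has finitely many extensions of degree at most $dN$.
Passing to a subsequence, we may number these places $w_{j,0} = v_j, w_{j,1}, \dots, w_{j,s}$ so that the following hold for every $i$.
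The field $L_{w_{j,i}}$ is identified with a fixed field $L_i$, the image $\pi_i \in L_i$ of $\pi$ is independent of $j$, and so is the exponent $n_i \ge 1$ of this place in \eqref{reciprocity}.

We apply Proposition \ref{limit} over $L_0, \dots, L_s$ in turn, and obtain characters $\psi^{(i)} \colon G_{L_i} \to \Z_\ell^*$.
The Weil numbers at the places dividing $\pi$ are now independent of $j$, and hence so is $R$.
By Lemma \ref{unramified}, the places not dividing $\ell\pi$ contribute trivially to \eqref{reciprocity} for $\psi_j$ modulo $\ell^{\lceil j/2 \rceil}$.
Letting $j$ tend to infinity, we get
\begin{equation*}
\prod_{i=0}^s \psi^{(i)}(\pi_i)^{n_i} = 1 \quad \text{in } \Z_\ell^*.
\end{equation*}

By \eqref{cyclotomic}, we have $\chi(\pi_i) \in R$ whenever $L_i$ has residue characteristic $\ell$.
Also $\ord_{L_i} \pi_i = 0$ unless $w_{j,i}$ divides $\pi$.
Thus Proposition \ref{limit} shows that $\psi^{(i)}(\pi_i) \in R$ for $i \ne 0$.
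For $i = 0$, condition $(*)$ holds by Lemma \ref{distinct}.
Hence $\psi^{(0)}(\pi_0) \in \gamma^m R$, where $\gamma$ is a transversal product and $m = \ord_{L_0} \pi_0 \ge 1$.
It follows that $\gamma^{m n_0} \in R$, which contradicts admissibility.
\end{proof}

We can now prove the main theorem.

\begin{theorem} \label{main}
There exists a constant $C(g,d,\pi)$ such that, for every $(K,A,v) \in \mathcal{A}(g,d,\pi)$, we have $\# I(A/K) \le C(g,d,\pi)$, and every member of $I(A/K)$ receives a $K$-isogeny of degree at most $C(g,d,\pi)$ from $A$.
\end{theorem}

\begin{proof}
Put $M = \prod_{\ell \le \ell_0} \ell^{\delta_\ell}$.
A primitive stable $U \subseteq T_\ell A$ with $\langle U, U \rangle \subseteq \ell \Z_\ell$ has a nonzero stable isotropic image in $A[\ell]$.
Thus Propositions \ref{large} and \ref{small} show that $A$ is $M$-anisotropic for every $(K,A,v) \in \mathcal{A}(g,d,\pi)$.
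Since admissibility is invariant under isogenies, the same holds for every member of $I(A/K)$.
By Lemma \ref{distinct}, the algebra $\End^0_K A$ is commutative, and there are finitely many possibilities for $F$.
The theorem now follows from Proposition \ref{isogeny} and Lemma \ref{counting}.
\end{proof}

\begin{corollary} \label{degree}
Theorem \ref{intro:degree} holds.
\end{corollary}

\begin{proof}
Its hypothesis says exactly that $v$ is $q$-admissible.
\end{proof}

\begin{corollary} \label{fixed}
Theorem \ref{intro:fixed} holds.
\end{corollary}

\begin{proof}
Let $\pi$ generate a positive power of the prime ideal of $v$.
Then $v$ is the only place dividing $\pi$, so $R$ is contained in the Galois closure of $K/\Q$.
Hence $v$ is $\pi$-admissible.
\end{proof}

\begin{corollary} \label{surfaces}
Let $A/\Q$ be a principally polarized abelian surface with potentially good reduction at $q$.
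Assume that over $\overline{\F}_q$ the reduction is either simple, or isogenous to a product of two non-isogenous ordinary elliptic curves.
Then $\# I(A/\Q) \le C(2,1,q)$.
Moreover at most $C(2,1,q)$ isomorphism classes of curves of genus two over $\Q$ have the same $L$-function as $A$.
\end{corollary}

\begin{proof}
Here $R = q^\Z$, and the reduction has no supersingular elliptic factor over $\overline{\F}_q$.
If a power of a Weil number were in $R$, then by Tate's theorem \cite{Tate} there would be such a factor.
If a power of $\alpha_1 \alpha_2$ were in $R$, then, comparing absolute values, we would have $\alpha_1^n = \overline{\alpha}_2^{\,n}$ for some $n \ge 1$.
Over the extension of degree $n$, the Frobenius polynomial would then be the square of a rational quadratic polynomial.
Since the surface is not supersingular, its slopes would be $0,0,1,1$.
By Honda--Tate theory \cite{Tate} it would be isogenous to the square of an elliptic curve, contrary to the assumption.
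The other transversal products are treated in the same way.
Thus the place $q$ is $q$-admissible, and Theorem \ref{main} applies.

By \cite{Faltings}, the Jacobian of a curve with the same $L$-function as $A$ belongs to $I(A/\Q)$.
By Torelli's theorem over $\Q$, the polarized Jacobian determines the curve.
\end{proof}

We close with examples in which the hypothesis is a congruence condition.

\begin{example}
Consider the curves of genus two over $\Q$ given by
\begin{equation*}
y^2 + h(x) y = f(x), \qquad h \equiv x, \quad f \equiv x^5 + 1 \pmod 2,
\end{equation*}
where $h, f \in \Z[x]$, $\deg h \le 3$, and $\deg f \le 6$.
The reduction modulo $2$ is smooth, and has four points over $\F_2$ and four points over $\F_4$.
Hence its Frobenius polynomial is $X^4 + X^3 + 2X + 4$.
For a root $\alpha$ we have $\alpha + \overline{\alpha} = (-1 \pm \sqrt{17})/2$, and $\alpha$ is not real, so the polynomial is irreducible.
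The $2$-adic valuations of its roots are $0, 1/2, 1/2, 1$.

Every root is conjugate to a $2$-adic unit, so none has a positive power in $2^\Z$.
A transversal product of two roots has absolute value $2$ and valuation $1/2$ or $3/2$, so it has no such power either.
Therefore, whatever the coefficients are, at most $C(2,1,2)$ curves of genus two over $\Q$ share the $L$-function of such a curve.
\end{example}

\begin{example}
Let $A_0/\Q$ be principally polarized of any dimension $g$, and assume that its $\ell$-adic Galois image is Zariski dense in $\GSp_{2g}$ for some $\ell$.
By Serre's theorem on Frobenius tori \cite{SerreRibet}, the Frobenius at $q$ generates a maximal torus for a set of primes $q$ of density one.
For such a prime, $q, \alpha_1, \dots, \alpha_g$ are multiplicatively independent.
Fix one of them.
Then $\# I(A/\Q) \le C(g,1,q)$ for every principally polarized $A/\Q$ which has good reduction at $q$ and the same Frobenius polynomial there as $A_0$.
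\end{example}

\end{document}
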